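# Large Data in $Q_\alpha^{-1}$ and Non-uniqueness for the Planar Navier–Stokes System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the smallness hypothesis in the $Q_\alpha^{-1}$ theory of the Navier–Stokes system cannot be removed, for any $\alpha\in(0,1)$ or any dimension $n\ge2$. In the plane, an explicit compactly supported velocity bounded by $C/|x|$ generates a continuum of global mild solutions that are smooth for $t>0$. Thus uniqueness fails for the unforced system in $L^{2,\infty}(\mathbb R^2)$. The energy of this datum diverges logarithmically at small scales, and the rate is optimal: every planar datum whose energy diverges like a small multiple of the logarithm has exactly one global solution in the corresponding class.

*Key words and phrases:* $Q_\alpha^{-1}$, weak $L^2$, Rayleigh equation, Floquet instability, incompressible Navier–Stokes system.

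## 1. Introduction and Summary

Our starting point is a scale of Carleson conditions which refines the one used by Koch and Tataru [KoT]. Throughout, $n\ge2$, $\|\cdot\|_p$ is the $L^p$ norm in the space variable, and $U\lesssim V$ stands for $U\le CV$.

**Definition 1.1.** For $\alpha\in[0,1)$ and a function $g$ on $(0,\infty)\times\mathbb R^n$, put
$$[g]_\alpha=\sup_{x\in\mathbb R^n,\ r>0}\Big(r^{2\alpha-n}\int_0^{r^2}\!\!\int_{|y-x|<r}|g(t,y)|^2t^{-\alpha}\,dy\,dt\Big)^{1/2}.$$
The spaces $Q_\alpha^{-1}$ and $X_\alpha$ are defined by the norms
$$\|f\|_{Q_\alpha^{-1}}=[e^{t\Delta}f]_\alpha,\qquad \|g\|_{X_\alpha}=\sup_{t>0}\sqrt t\,\|g(t)\|_\infty+[g]_\alpha .$$

These are the spaces $Q^{-1}_{\alpha;\infty}$ and $X_{\alpha;\infty}$ of Xiao [X]. They decrease as $\alpha$ increases, and $Q_0^{-1}=BMO^{-1}$. We use the same symbols for vector fields.

A *mild solution* of the Navier–Stokes system with divergence-free datum $a$ is a solution of
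$$u=e^{t\Delta}a-B(u,u),\qquad B(u,v)(t)=\int_0^te^{(t-s)\Delta}\mathbb P\nabla\cdot(u\otimes v)\,ds,\tag{1.1}$$
where $\mathbb P$ is the Leray projection. By [X, Theorem 1.2], a datum that is small in $Q_\alpha^{-1}$ has a unique small solution in $X_\alpha$. The case $\alpha=0$ is the theorem of [KoT]. We ask how much smallness is needed.

For $\alpha=0$ some is needed. Coiculescu and Palasek [CoP] found non-uniqueness for large data in $BMO^{-1}(\mathbb T^3)$, and Miao, Nie and Ye [MNY] did so on $\mathbb T^2$. Cheskidov, Dai and Palasek [CDP] obtained several solutions in the Koch–Tataru class even from smooth data.

In $\mathbb R^3$, uniqueness fails for data of size $1/|x|$. There is a computer-assisted proof by Hou, Wang and Yang [HWY] and an analytic one by Hou, Qin, Song and Zhang [HQSZ]. A further construction, by Buckmaster, Coiculescu and Li, is described in [BiC, §1.2].

In the plane, large data are known to be well behaved in $L^2$, in critical Besov spaces with finite indices [GaP], in the closure of the Schwartz class in $BMO^{-1}$ [Ge], and when the vorticity is a finite measure [GaG]. Weak solutions are not unique in $C_tL^p$ for $p<2$ [ChL]. For large data of size $1/|x|$, self-similar and discretely self-similar solutions exist [AGKR], [GLX], and Albritton, Guillod, Korobkov and Ren [AGKR] gave numerical evidence of non-uniqueness. To our knowledge, non-uniqueness has not been proved for data in $L^{2,\infty}(\mathbb R^2)$, or in $Q_\alpha^{-1}(\mathbb R^2)$ with $\alpha>0$.

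Our first result settles both cases. Write $x^\perp=(-x_2,x_1)$ and
$$a_N(x)=\cos(N\log|x|)\,\frac{x^\perp}{|x|^2},\qquad x\in\mathbb R^2 .$$

**Theorem 1.1.** *There are $N_0\geq1$ and, for each $N\ge N_0$, a number $\beta_0(N)$ with the following property. Let $\beta\ge\beta_0(N)$, let $b\in L^2\cap L^4(\mathbb R^2)$ be divergence-free, and set*
$$a=\beta\,1_{\{|x|<1\}}\,a_N+b .$$

*(i) Equation (1.1) has pairwise distinct global solutions $u^\vartheta$, $\vartheta\in[-1,1]$. They are smooth for $t>0$ and satisfy*
$$\sup_{t>0}\Big(\sqrt t\,\|u^\vartheta(t)\|_\infty+\|u^\vartheta(t)-e^{t\Delta}a\|_2\Big)<\infty,\qquad \lim_{t\to0}\|u^\vartheta(t)-e^{t\Delta}a\|_2=0 .$$
*In particular $u^\vartheta\in L^\infty(0,\infty;L^{2,\infty})$.*

*(ii) With $C$ independent of $\alpha\in[0,1)$,*
$$\|a\|_{Q_\alpha^{-1}}+\|u^\vartheta\|_{X_\alpha}\le \frac{C}{1-\alpha}.$$
*The fields $(u^\vartheta(t,x_1,x_2),0,\dots,0)$ are distinct mild solutions on $\mathbb R^n$ with a common datum, and they obey the same bound.*

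So in each dimension one datum shows, for all $\alpha$ at once, that the theorem of [X] does not extend to large data. The new case is $n=2$, since the three-dimensional data mentioned above already lie in every $Q_\alpha^{-1}$. The proof also applies to $\beta a_N$ itself, which is discretely self-similar with factor $e^{2\pi/N}$ (see Remark 2.5).

To say how far uniqueness does extend, we measure the divergence of the energy.

**Definition 1.2.** Let $n=2$.

(i) If $a$ is a tempered distribution with $e^{t\Delta}a\in L^2$ for all $t>0$, put
$$\mathcal E(a)=\limsup_{t\to0}\frac{\|e^{t\Delta}a\|_2^2}{\log(1/t)} .$$

(ii) $X_{\log}$ consists of all $u\in C((0,\infty);L^2)$ that are bounded on $[t_0,\infty)\times\mathbb R^2$ for every $t_0>0$ and satisfy $\|u(t)\|_2^2=O(\log(1/t))$ as $t\to0$.

**Theorem 1.2.** *Let $a$ be divergence-free.*

*(i) There is $c_n>0$ such that, if $\alpha\in(0,1)$, $a\in Q_\alpha^{-1}(\mathbb R^n)$ and $\|a\|_{BMO^{-1}}\le c_n\alpha$, then the Koch–Tataru solution satisfies $\|u\|_{X_\alpha}\lesssim\|a\|_{Q_\alpha^{-1}}$. No smallness in $Q_\alpha^{-1}$ is required.*

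*(ii) There is an absolute constant $\varepsilon_0>0$ such that, if $n=2$ and $\mathcal E(a)<\varepsilon_0$, then (1.1) has exactly one solution in $X_{\log}$. On the other hand, the data of Theorem 1.1 have $\mathcal E(a)<\infty$, and all the $u^\vartheta$ lie in $X_{\log}$.*

*(iii) If $n=2$ and $a$ has compact support, then*
$$\mathcal E(a)\le e\,\limsup_{\alpha\to1}\,(1-\alpha)^2\|a\|_{Q_\alpha^{-1}}^2 .$$

Hence, for compactly supported planar data, unique solvability in $X_{\log}$ holds when $\|a\|_{Q_\alpha^{-1}}=o((1-\alpha)^{-1})$ and can fail when $\|a\|_{Q_\alpha^{-1}}=O((1-\alpha)^{-1})$.

Part (ii) puts no smallness condition on the solution, and it allows data that are large at arbitrarily small scales. For example, let $\varphi\in C_c^\infty$ be nonzero and divergence-free, let $\mu_j=2^{2^j}$, and take $a=\sum_j j\mu_j\varphi(\mu_jx)$. Then $\mathcal E(a)=0$, although $a\notin BMO^{-1}$. Part (i) is an elementary persistence statement in the spirit of [FLZZ].

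Two questions are left open. We do not obtain non-uniqueness for exactly $(-1)$-homogeneous data, which is the scenario of [AGKR]. Nor do we decide whether, for a fixed $\alpha>0$, a small datum can have a second, large solution in $X_\alpha$.

Theorem 1.1 is proved in Section 2. The passage from instability in similarity variables to non-uniqueness follows Jia and Šverák [JS]. Deducing that instability from an inviscid one at large amplitude is the idea of Vishik [V] and of Albritton, Brué and Colombo [ABC], who needed a force. Floquet modes of discretely self-similar flows are used in the work of Buckmaster, Coiculescu and Li, and a related approach to the Euler equations is announced in [BiC]. Averaging for oscillating shear flows goes back to [BFY].

What is specific to our argument is the following. The heat flow of $\beta a_N$ is an exact unforced solution. For large $N$, its frozen Rayleigh operators are governed by a single averaged operator, independent of the phase. This gives a spectral gap that stays open at all times, so the instability survives for large $\beta$.

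Section 3 proves Theorem 1.2 by means of a stability estimate in $\dot H^{-1/2}$ and Schonbek's Fourier splitting [Sc].

We use two classical facts (see [Le], [Ka]).

**(F1)** The kernel of $e^{t\Delta}\mathbb P\nabla\cdot$ is bounded by $C(\sqrt t+|x|)^{-n-1}$. Hence this operator has norm $\lesssim t^{-1/2}$ on $L^2$ and on $L^\infty$.

**(F2)** A divergence-free datum in $L^2(\mathbb R^2)$ has a unique Leray solution $U\in C([0,\infty);L^2)$. It is mild, lies in every $H^k$ for $t>0$, depends continuously on the datum in $L^2$, and satisfies the energy equality. Moreover, $\|\nabla U(t)\|_2$ is nonincreasing and $\sup_t\sqrt t\|U(t)\|_\infty<\infty$. Any bounded mild solution in $C([0,T];L^2)$ with the same datum equals $U$.

## 2. Proof of Theorem 1.1

Until the last step of this section $n=2$. A field $\Omega(|x|)x^\perp$ is divergence-free, and its convective term $-\Omega^2x$ is a gradient. Also,
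$$\Delta(\Omega x^\perp)=(\Omega''+3r^{-1}\Omega')x^\perp ,$$
so under the heat flow $\Omega$ evolves as a radial function on $\mathbb R^4$. Let $p_t$ be the heat kernel of $\mathbb R^4$, and put
$$H_N(r)=\big(p_{N^{-2}}*|\cdot|^{-2+iN}\big)(re_1),\qquad \Omega_{N,\phi}=\operatorname{Re}(e^{i\phi}H_N).$$
By scaling,
$$\bar u(t,x):=\beta e^{t\Delta}a_N(x)=\beta\ell^{-2}\,\Omega_{N,\phi}(|x|/\ell)\,x^\perp,\qquad \ell=N\sqrt t,\quad \phi=N\log\ell,\tag{2.1}$$
and $\mathbb P\nabla\cdot(\bar u\otimes\bar u)=0$.

For fixed $N$, the function $H_N(|x|)$ is smooth and its derivatives of order $k$ are $O((1+|x|)^{-2-k})$. Thus, with $\lambda=e^{2\pi/N}$,
$$\lambda\bar u(\lambda^2t,\lambda x)=\bar u(t,x),\qquad |\nabla^k\bar u(t,x)|\le C_{N,\beta,k}(\sqrt t+|x|)^{-1-k}.\tag{2.2}$$

We need four lemmas. The first describes the profile for large $N$.

**Lemma 2.1.** *Let $g(r)=r^{-2}e^{-1/r^2}$. Then $C_0:=\sup_{N\ge1,\,r>0}|H_N(r)|$ is finite, and*
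$$\lim_{N\to\infty}\ \sup_{r>0}\big|H_N(r)-r^{iN}g(r)\big|=0 .$$

*Proof.* Since $|z|^{-2}$ is superharmonic in $\mathbb R^4$, we have $|H_N(r)|\le r^{-2}$. Next, in the sense of distributions on $\mathbb R^4$,
$$\Delta^2|z|^{2+iN}=iN(2+iN)^2(4+iN)|z|^{-2+iN}.$$
Taking $t=N^{-2}$, we get
$$|H_N(r)|\le N^{-4}\int|\Delta^2p_t(z)|\,|re_1-z|^2dz\lesssim r^2+N^{-2}.$$
These two bounds show that $C_0<\infty$. They also reduce the second assertion to $r$ in a compact subset of $(0,\infty)$.

On such a set write
$$r^{-iN}H_N(r)=\int p_1(z)\,r^{-iN}\,|re_1+z/N|^{-2+iN}dz .$$
The region $|z|>Nr/2$ contributes $O(N^2e^{-cN^2r^2})$. On the rest, the integrand is bounded by $4r^{-2}p_1(z)$ and converges locally uniformly to $r^{-2}e^{iz_1/r}p_1(z)$. The integral of this limit is $g(r)$. ∎

Fix an integer $m\ge2$. We identify $\mathcal H=L^2((0,\infty),r\,dr)$ with the space of vorticities $f(r)e^{im\theta}$. The corresponding stream function is $\psi_f(r)e^{im\theta}$, where
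$$\psi_f(r)=-\frac1{2m}\int_0^\infty\min\Big(\frac rs,\frac sr\Big)^mf(s)\,s\,ds,\qquad |\psi_f(r)|\lesssim r\|f\|_{\mathcal H}.$$

Let $\Omega=\Omega_{N,\phi}$ and $\Theta=\Omega''+3r^{-1}\Omega'$. The Euler vorticity equation linearized at $\Omega x^\perp$ reads $\partial_tf=A_\phi f$, with
$$A_\phi=J_\phi+K_\phi,\qquad J_\phi f=-im\Omega f,\qquad K_\phi f=im\Theta\psi_f .$$
The operator $J_\phi$ is bounded and skew-adjoint. Since $|\Theta|\le C_N(1+r)^{-4}$, the operator $K_\phi$ is Hilbert–Schmidt. Hence the spectrum of $A_\phi$ off the imaginary axis consists of eigenvalues. Both $J_\phi$ and $K_\phi$ are linear in $(\cos\phi,\sin\phi)$.

**Lemma 2.2.** *There exist $m\ge2$, $\gamma>0$ and $N_0$ such that, for all $N\ge N_0$ and all $\phi$, the spectrum of $A_\phi$ avoids the line $\operatorname{Re}z=m\gamma$ and contains a point to its right.*

*Proof.* We use the variable $y=\log r$, and in this proof primes denote $y$-derivatives. For $\mathsf a,\mathsf b\in L^\infty(\mathbb R)$ define
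$$\mathcal T[\mathsf a,\mathsf b](\eta,q)=\big(\eta'-\eta-\mathsf aq,\ \ q'+q-(m^2-1)\mathsf b\eta\big).$$
This is a bounded operator from $H^{1/2}(\mathbb R)^2$ to $H^{-1/2}(\mathbb R)^2$, and its kernel lies in $H^1(\mathbb R)^2$.

Suppose that $1/\mathsf a$ is bounded and that $(\eta,q)$ is a nonzero element of the kernel. Then $\eta\ne0$. Testing the second equation with $\bar\eta$ gives
$$\int\Big(\mathsf a^{-1}|\eta'-\eta|^2+(m^2-1)\mathsf b|\eta|^2\Big)dy=0.\tag{2.3}$$

*Step 1. Reduction to a first-order system.* For $\operatorname{Im}c>0$ put
$$D=\Omega_{N,\phi}(e^y)-c,\qquad \mathcal T_{N,\phi}(c)=\mathcal T[D^{-2},D^2].$$
We claim that $-imc$ is an eigenvalue of $A_\phi$ if and only if $\mathcal T_{N,\phi}(c)$ has a nonzero kernel.

The eigenvalue equation is $Df=\Theta\psi_f$. In the variable $y$ we have $\psi_f=-\frac1{2m}e^{-m|\cdot|}*(r^2f)$ and $r^2\Theta=D''+2D'$. For an eigenfunction, $|r^2f|\lesssim e^{-|y|}$. So $\psi=\psi_f$ belongs to $H^2(\mathbb R)$ and solves
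$$D(\psi''-m^2\psi)=(D''+2D')\psi.\tag{2.4}$$
Conversely, a nonzero solution $\psi\in H^2(\mathbb R)$ of (2.4) yields the eigenfunction $f=\Theta\psi/D\in\mathcal H$.

With $\eta=\psi/D$, equation (2.4) becomes
$$(D^2\eta')'-(D^2)'\eta-m^2D^2\eta=0 .$$
With $q=D^2(\eta'-\eta)$, this is exactly $\mathcal T_{N,\phi}(c)(\eta,q)=0$. Since $D^{\pm1}$, $D'$ and $D''$ are bounded, the claim follows.

For such an eigenvalue, (2.3) says that $\int(\Omega-c)^2d\mu=0$ for some probability measure $\mu$. As in Howard's semicircle theorem [Ho], the real and imaginary parts give $|c|^2=\int\Omega^2d\mu$. Therefore
$$|c|\le C_0.\tag{2.5}$$

*Step 2. The averaged operator.* Let $G(y)=g(e^y)$. Then $0<G\le G(0)=1/e$, and $G$ vanishes at $\pm\infty$. Define
$$\mathcal T(c)=\mathcal T\Big[\frac1{2\pi}\int_0^{2\pi}\frac{d\phi}{(G\cos\phi-c)^2},\ \ \frac{G^2}2+c^2\Big].$$
The symbol of $\mathcal T[c^{-2},c^2]$ at frequency $\zeta$ has determinant $-(\zeta^2+m^2)$, so this operator is invertible. The operator $\mathcal T(c)$ differs from it by multiplications by bounded functions vanishing at infinity, and these are compact from $H^{1/2}$ to $H^{-1/2}$. Thus $\mathcal T(c)$ is an analytic family of Fredholm operators of index zero on $\{\operatorname{Im}c>0\}$.

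For $c=i\sigma$, the mean of $(G\cos\phi-c)^{-1}$ is $i(\sigma^2+G^2)^{-1/2}$. Differentiating in $c$, we find that the first coefficient of $\mathcal T(i\sigma)$ is $-1/P_\sigma$, where
$$P_\sigma=\sigma^{-1}(\sigma^2+G^2)^{3/2}\ge\sigma^2 .$$
The left side of (2.3) is then $-\mathcal Q_\sigma(\eta)$, with
$$\mathcal Q_\sigma(\eta)=\int\Big(P_\sigma|\eta'-\eta|^2+(m^2-1)\big(\sigma^2-\tfrac12G^2\big)|\eta|^2\Big)dy .$$
Note that $\|\eta'-\eta\|_2=\|\eta\|_{H^1}$. The function
$$\omega(\sigma)=\inf\{\mathcal Q_\sigma(\eta):\|\eta\|_{H^1}=1\}$$
is continuous, and $\omega(1)\ge1$. By (2.3), $\mathcal T(i)$ is invertible. The analytic Fredholm theorem now shows that the set $\Sigma$ on which $\mathcal T(c)$ is not invertible is discrete in the upper half-plane.

We have $G^2/2>1/100$ near $y=0$. Using a fixed test function supported there, we choose $m$ so large that $\omega(1/10)<0$. Then $\omega(\sigma_*)=0$ for some $\sigma_*\in(1/10,1)$.

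The form $\mathcal Q_{\sigma_*}$ is a coercive form minus a weakly continuous one. So a minimizing sequence has a nonzero weak limit $\eta$, and $\mathcal Q_{\sigma_*}(\eta)=0$. Its Euler–Lagrange equation says that $(\eta,-P_{\sigma_*}(\eta'-\eta))$ lies in the kernel of $\mathcal T(i\sigma_*)$. Hence $i\sigma_*\in\Sigma$.

*Step 3. Convergence.* We show that
$$\|\mathcal T_{N,\phi}(c)-\mathcal T(c)\|\to0\qquad(N\to\infty),\tag{2.6}$$
uniformly in $\phi$ and in $c$ in compact subsets of the upper half-plane.

By Lemma 2.1, replacing $\Omega_{N,\phi}(e^y)$ by $G(y)\cos(Ny+\phi)$ changes the coefficients by $o(1)$ in $L^\infty$. The remaining differences of coefficients, say $W_N$, satisfy $|W_N|\lesssim G$. By the Riemann–Lebesgue lemma they tend to zero weak-$*$, with the stated uniformity.

Let $\eta_1,\eta_2$ range over the unit ball of $H^{1/2}$. The part of $\int W_N\eta_1\eta_2$ over $|y|>R$ is uniformly small when $R$ is large. On $(-R,R)$ the products $\eta_1\eta_2$ form a precompact subset of $L^1$, on which weak-$*$ convergence is uniform. This proves (2.6).

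*Step 4. Conclusion.* Choose $\gamma\in(0,\sigma_*)$ such that the line $\operatorname{Im}c=\gamma$ misses the countable set $\Sigma$. For large $N$, (2.6) makes $\mathcal T_{N,\phi}(c)$ invertible whenever $\operatorname{Im}c=\gamma$ and $|c|\le C_0$. By Step 1 and (2.5), $A_\phi$ has no spectrum on the line $\operatorname{Re}z=m\gamma$.

Next take a closed disc in $\{\operatorname{Im}c>\gamma\}$, centered at $i\sigma_*$, whose boundary misses $\Sigma$. For large $N$, the operators $\mathcal T_{N,\phi}(c)$ are Fredholm of index zero on the disc, and on its boundary they have inverses bounded uniformly in $N$ and $\phi$.

If they were invertible on the whole disc, the maximum principle would give the same bound at $i\sigma_*$. For large $N$ this contradicts (2.6), because $\mathcal T(i\sigma_*)$ has a nonzero kernel. So $\mathcal T_{N,\phi}(c)$ has a nonzero kernel at some point of the disc. The corresponding eigenvalue has real part $m\operatorname{Im}c>m\gamma$. ∎

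From now on $m$, $\gamma$ and $N\ge N_0$ are fixed. We turn to the linear equation
$$\partial_tw-\Delta w+\mathbb P\nabla\cdot(\bar u\otimes w+w\otimes\bar u)=-\mathbb P\nabla\cdot F,\tag{2.7}$$
understood in the mild sense on compact subintervals of $(0,\infty)$. Let $L^2_{\rm div}$ be the space of complex divergence-free fields in $L^2$.

By (F1) and (2.2), equation (2.7) is a Volterra equation with an integrable kernel singularity. It is therefore uniquely solvable from any $w(s)\in L^2_{\rm div}$, and for $s<t\le\lambda^4s$,
$$\|w(t)\|_2+\sqrt{t-s}\,\|w(t)\|_\infty\lesssim\|w(s)\|_2+\sup_{s<t'<t}\big(\sqrt{t'}\|F(t')\|_2+t'\|F(t')\|_\infty\big).\tag{2.8}$$

When $F=0$, we write $w(t)=S(t,s)w(s)$. In this case $H^k$ regularity is propagated, and on the same interval
$$\sqrt{t-s}\,\|\nabla S(t,s)w\|_2\lesssim\|w\|_2.\tag{2.9}$$
The constants depend on $N$ and $\beta$. By scaling, they do not depend on $s$.

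**Lemma 2.3.** *There is $\beta_0(N)$ such that, for every $\beta\ge\beta_0(N)$, there are $v_1\in L^2_{\rm div}$ and $\kappa_1>0$ with*
$$\limsup_{t\to\infty}\ t^{1/2-\kappa_1}\|\nabla S(t,1)v_1\|_2>0 .$$

*Proof.* Take $f_0\in C_c^\infty(0,\infty)$. Solve (2.7) with $F=0$ from the time $t=N^{-2}$, with initial value $\nabla^\perp(\psi_{f_0}e^{im\theta})$, which lies in every $H^k$.

By rotational symmetry, the vorticity of the solution has the form $\ell^{-2}f(\tau,|x|/\ell)e^{im\theta}$, where $\ell=N\sqrt t=e^\tau$. By (2.1),
$$\partial_\tau f=\mathcal Lf+\epsilon^{-1}A_{N\tau}f,\qquad f(0)=f_0,\qquad \epsilon=\frac{N^2}{2\beta}.$$
Here $\mathcal L=2N^{-2}\Delta+x\cdot\nabla+2$ acts on the $m$-th angular mode. It generates the semigroup
$$e^{\tau\mathcal L}f=e^{2\tau}\big(e^{(e^{2\tau}-1)N^{-2}\Delta}f\big)(e^\tau\cdot),$$
whose norm on $\mathcal H$ is at most $e^\tau$.

The $L^2$ norm of the vorticity is a constant times $t^{-1/2}\|f(\tau)\|_{\mathcal H}$. So it suffices to make $f$ grow exponentially in $\tau$. Put $s=\tau/\epsilon$, and let $U_{\epsilon,\phi}(s)$ be the evolution operator, starting at $s=0$, of
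$$\partial_sf=(\epsilon\mathcal L+A_{\phi+N\epsilon s})f .$$

*Step 1. Comparison with the frozen flow.* For each fixed $s_0>0$ we claim that
$$\limsup_{\epsilon\to0}\ \sup_\phi\|U_{\epsilon,\phi}(s_0)-e^{s_0A_\phi}\|\le2.\tag{2.10}$$
By Duhamel's formula, $U_{\epsilon,\phi}(s_0)$ differs from $e^{s_0(\epsilon\mathcal L+A_\phi)}$ by $O(\epsilon)$ in norm. The latter operator is Lipschitz in $\phi$, uniformly for $0\le\epsilon\le1$. We may therefore fix $\phi$.

Let $V_\epsilon(s)=e^{s(\epsilon\mathcal L+J_\phi)}$. Since $J_\phi$ is skew-adjoint, $\|V_\epsilon(s)\|\le e^{\epsilon s}$. The operators $e^{\epsilon s\mathcal L}$ and their adjoints tend strongly to the identity. Expanding in powers of $J_\phi$, we see that $V_\epsilon(s)\to V_0(s)$ and $V_\epsilon(s)^*\to V_0(s)^*$ strongly. As $K_\phi$ is compact,
$$V_\epsilon(s)K_\phi\to V_0(s)K_\phi\quad\text{and}\quad K_\phi V_\epsilon(s)\to K_\phi V_0(s)\qquad\text{in norm}.$$

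Now expand $e^{s_0(\epsilon\mathcal L+A_\phi)}-V_\epsilon(s_0)$ in its Dyson series in $K_\phi$. In each term, every factor $V_\epsilon$ stands next to a factor $K_\phi$. By dominated convergence, the sum converges in norm to $e^{s_0A_\phi}-V_0(s_0)$. Finally, $\|V_\epsilon(s_0)-V_0(s_0)\|\le e^{\epsilon s_0}+1$, and (2.10) follows.

*Step 2. An invariant cone.* The union over $\phi$ of the spectra of $A_\phi$ is compact. By Lemma 2.2 it avoids a strip $|\operatorname{Re}z-m\gamma|\le d$ with $d>0$.

Let $\Pi_\phi\ne0$ be the Riesz projection for the part of the spectrum to the right of the strip, and let $\Pi_\phi^-=I-\Pi_\phi$. These projections are norm continuous in $\phi$, and their norms are bounded by some $C_1\ge1$. Integration over fixed contours gives, for $s\ge0$ and uniformly in $\phi$,
$$\|e^{sA_\phi}\Pi_\phi^-\|\lesssim e^{m\gamma s},\qquad \|e^{-sA_\phi}\Pi_\phi\|\lesssim e^{-(m\gamma+d)s}.$$
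Hence we can fix $s_0$ and $\Gamma\ge24C_1$ such that, for all $\phi$ and $f$,
$$\|e^{s_0A_\phi}\Pi_\phi f\|\ge\Gamma\|\Pi_\phi f\|,\qquad \|e^{s_0A_\phi}\Pi_\phi^-f\|\le\tfrac14\Gamma\|\Pi_\phi^-f\| .$$

Write $U=U_{\epsilon,\phi}(s_0)$ and $\tilde\phi=\phi+N\epsilon s_0$. If $\epsilon$ is small enough, which is our condition on $\beta$, then (2.10) and the continuity of $\Pi_\phi$ give
$$\|\Pi_{\tilde\phi}U-e^{s_0A_\phi}\Pi_\phi\|\le3C_1,\qquad \|\Pi^-_{\tilde\phi}U-e^{s_0A_\phi}\Pi^-_\phi\|\le3C_1 .$$
Suppose that $\|\Pi_\phi^-f\|\le\|\Pi_\phi f\|$. Then $\|f\|\le2\|\Pi_\phi f\|$, and so
$$\|\Pi_{\tilde\phi}Uf\|\ge\tfrac34\Gamma\|\Pi_\phi f\|,\qquad \|\Pi_{\tilde\phi}^-Uf\|\le\tfrac12\Gamma\|\Pi_\phi f\| .$$
Thus the cone condition passes from each step to the next, and each step multiplies $\|\Pi f\|$ by at least $18$.

By density we may choose $f_0$ with $\|\Pi_0^-f_0\|<\|\Pi_0f_0\|$. Then $\|f(j\epsilon s_0)\|\gtrsim e^j$ for all $j\ge0$. The lemma follows with $\kappa_1=1/(2\epsilon s_0)$, where $v_1$ is the value of the solution at $t=1$. ∎

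Fix $\beta\ge\beta_0(N)$. For $\delta>0$ and $0<T\le1$, let $Y_T$ be the space of real $w\in C((0,T];L^2_{\rm div})$, and $Z_T$ the space of real measurable tensor fields $F$, with finite norms
$$\|w\|_{Y_T}=\sup_{t\le T}t^{-\delta}\big(\|w\|_2+\sqrt t\|w\|_\infty\big),\qquad \|F\|_{Z_T}=\sup_{t\le T}t^{-\delta}\big(\sqrt t\|F\|_2+t\|F\|_\infty\big).$$

**Lemma 2.4.** *There is $\delta\in(0,1/4)$ for which the following hold.*

*(i) Equation (2.7) with $F=0$ has a real solution $v$ on $(0,\infty)$ that does not vanish identically on any interval $(0,T)$, and $\|v\|_{Y_T}\to0$ as $T\to0$.*

*(ii) There is a linear operator $\mathcal G:Z_T\to Y_T$, with norm bounded independently of $T$, such that $w=\mathcal GF$ solves (2.7).*

*Proof.* Let $\mathcal Dw=\lambda w(\lambda\,\cdot)$, which is unitary on $L^2_{\rm div}$, and let $t_k=\lambda^{2k}$. Define $\mathcal M=\mathcal DS(\lambda^2,1)$. By (2.2),
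$$\mathcal D^{k+1}S(t_{k+1},t_k)=\mathcal M\mathcal D^k\qquad(k\in\mathbb Z).\tag{2.11}$$

Duhamel's formula gives
$$S(\lambda^2,1)w-e^{(\lambda^2-1)\Delta}w=-\int_1^{\lambda^2}e^{(\lambda^2-s)\Delta}\mathbb P\nabla\cdot\big(\bar u\otimes S(s,1)w+S(s,1)w\otimes\bar u\big)ds .$$
For $s>1$, the operator $S(s,1)$ maps $L^2_{\rm div}$ into $H^1$. Multiplication by $\bar u(s)$ is compact from $H^1$ to $L^2$, since $\bar u(s)$ vanishes at infinity. So the integrand is a compact operator, and its norm is integrable in $s$.

Thus $\mathcal M$ is a contraction plus a compact operator. Its spectrum in $\{|z|>1\}$ consists of isolated eigenvalues.

If the spectral radius of $\mathcal M$ were at most $1$, then (2.8), (2.9) and (2.11) would give $\sqrt t\|\nabla S(t,1)v_1\|_2=O(t^\kappa)$ for every $\kappa>0$. This contradicts Lemma 2.3. Hence
$$\mathcal Mv_0=\mu v_0,\qquad v_0\neq0,\qquad |\mu|=\lambda^{2\kappa},\quad\kappa>0 .$$
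We may assume that $\operatorname{Re}v_0\ne0$. Choose $0<\delta<\min(\kappa,1/4)$ so that the circle $|z|=\lambda^{2\delta}$ contains no spectrum of $\mathcal M$.

(i) By (2.11), there is a solution on $(0,\infty)$ that takes the value $\mu^k\mathcal D^{-k}v_0$ at $t_k$ for every $k\in\mathbb Z$. Let $v$ be its real part. By (2.8),
$$\|v(t)\|_2+\sqrt t\|v(t)\|_\infty\lesssim t^\kappa ,$$
so $\|v\|_{Y_T}\lesssim T^{\kappa-\delta}$. Since $v(1)\ne0$, forward uniqueness shows that $v$ cannot vanish on an interval $(0,T)$.

(ii) Extend $F$ by zero for $t>T$. Let $z_k$ be the value at $t_{k+1}$ of the solution of (2.7) that vanishes at $t_k$, and put $g_k=\mathcal D^{k+1}z_k$. By (2.8), $\|g_k\|_2\lesssim\lambda^{2k\delta}\|F\|_{Z_T}$.

Let $\Pi$ be the Riesz projection of $\mathcal M$ for the spectrum outside the chosen circle. On its range $\mathcal M$ is invertible. Set
$$x_k=\sum_{j<k}\mathcal M^{k-1-j}(I-\Pi)g_j-\sum_{j\ge k}\mathcal M^{k-1-j}\Pi g_j .$$
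Both series converge geometrically, and
$$\|x_k\|_2\lesssim\lambda^{2k\delta}\|F\|_{Z_T},\qquad x_{k+1}=\mathcal Mx_k+g_k .$$
By (2.11), there is a solution $w$ of (2.7) on $(0,\infty)$ with $w(t_k)=\mathcal D^{-k}x_k$. Applying (2.8) with $s=t_k$ and $t\in[t_{k+1},t_{k+2}]$ gives $\|w\|_{Y_T}\lesssim\|F\|_{Z_T}$. We take $\mathcal GF=\operatorname{Re}w$. ∎

**Proof of Theorem 1.1.**

*Step 1. Local solutions.* The field $a-\beta a_N$ is divergence-free and lies in $L^4$. Put $h=e^{t\Delta}(a-\beta a_N)$. Then
$$\|h\|_4\lesssim1,\qquad\|h\|_\infty\lesssim t^{-1/4},\qquad\|\bar u\|_4\lesssim t^{-1/4},\qquad\|\bar u\|_\infty\lesssim t^{-1/2}.$$
We look for $u=\bar u+h+w=e^{t\Delta}a+w$. Define
$$F(w)=F_0+h\otimes w+w\otimes h+w\otimes w,\qquad F_0=\bar u\otimes h+h\otimes\bar u+h\otimes h .$$
Hölder's inequality gives
$$\|F_0\|_{Z_T}\lesssim T^{1/4-\delta},\qquad \|h\otimes w\|_{Z_T}\lesssim T^{1/4}\|w\|_{Y_T},\qquad \|w\otimes\tilde w\|_{Z_T}\lesssim T^\delta\|w\|_{Y_T}\|\tilde w\|_{Y_T}.$$

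By Lemma 2.4, there is $T>0$ such that, for every $\vartheta\in[-1,1]$, the map
$$w\mapsto\vartheta v+\mathcal GF(w)$$
is a contraction of the closed unit ball of $Y_T$. Let $w^\vartheta$ be its fixed point. The identity $\vartheta v=w^\vartheta-\mathcal GF(w^\vartheta)$ shows that $w^\vartheta$ determines $\vartheta$. So the fixed points are pairwise distinct.

Put $u^\vartheta=e^{t\Delta}a+w^\vartheta$. Since $w^\vartheta$ solves (2.7) with $F=F(w^\vartheta)$, and $\mathbb P\nabla\cdot(\bar u\otimes\bar u)=0$, we have for $0<s<t\le T$
$$w^\vartheta(t)=e^{(t-s)\Delta}w^\vartheta(s)-\int_s^te^{(t-t')\Delta}\mathbb P\nabla\cdot(u^\vartheta\otimes u^\vartheta)\,dt' .$$
Here $\|w^\vartheta(s)\|_2\le s^\delta$ and $\|u^\vartheta\otimes u^\vartheta(t')\|_2\lesssim t'^{-1/2}$. Letting $s\to0$, we obtain (1.1) on $(0,T]$.

*Step 2. Global solutions.* Since $a\in L^1+L^2$, we have $u^\vartheta(t)\in L^2\cap L^\infty$ for $0<t\le T$. By (F2), $u^\vartheta$ is smooth for $t>0$, and it extends globally as the Leray solution starting at time $T/2$. The bounds in (i) follow from Step 1 for $t\le T$ and from (F2) for $t\ge T$.

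Moreover,
$$\big|e^{t\Delta}(1_{\{|x|<1\}}a_N)\big|\le e^{t\Delta}|x|^{-1}\lesssim(|x|+\sqrt t)^{-1}.$$
So both $e^{t\Delta}a$ and $u^\vartheta$ are sums of a term bounded by $C(|x|+\sqrt t)^{-1}$ and a term bounded in $L^\infty(0,\infty;L^2)$. This completes (i).

*Step 3. The $Q$-norms.* By the last decomposition, for $t<r^2$,
$$\int_{|y-x|<r}\big(|e^{t\Delta}a|^2+|u^\vartheta(t)|^2\big)dy\lesssim1+\log\frac{r^2}t .$$
Also,
$$r^{2\alpha-2}\int_0^{r^2}\Big(1+\log\frac{r^2}t\Big)t^{-\alpha}dt=\frac1{1-\alpha}+\frac1{(1-\alpha)^2}.$$
This proves (ii) for $n=2$.

Let $n\ge3$. On fields that depend only on $(x_1,x_2)$ and have only their first two components nonzero, the operators in (1.1) reduce to the planar ones. A ball of radius $r$ in $\mathbb R^n$ is contained in the product of a disc of radius $r$ and a cube of side $2r$. So the extended fields are mild solutions and satisfy the same bound. ∎

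**Remark 2.5.** Step 1 uses only that $a-\beta a_N\in L^4$. It therefore gives a continuum of solutions on $(0,T]$ for $a=\beta a_N$. For any prescribed $\lambda_0>1$, we may take $N$ to be a large integer multiple of $2\pi/\log\lambda_0$. Thus non-uniqueness occurs among discretely self-similar data for every scaling factor.

## 3. Proof of Theorem 1.2

Two lemmas are needed for part (ii). In both of them $n=2$, and $\|\cdot\|_{(s)}$ denotes the norm of $\dot H^s$. By Plancherel's formula,
$$\|e^{t\Delta}\mathbb P\nabla\cdot F\|_{(-1/2)}\lesssim t^{-3/4}\|F\|_1.\tag{3.1}$$
In particular, for $u\in X_{\log}$ the integral $B(u,u)(t)$ converges in $\dot H^{-1/2}$. By (F2), a mild solution in $X_{\log}$ is a Leray solution on every interval $[t_0,\infty)$ with $t_0>0$.

**Lemma 3.1.** *There is an absolute constant $C_*>0$ with the following property. If $u_1,u_2$ are Leray solutions on $[t_0,\infty)$ and $w=u_1-u_2$ satisfies $w(t_0)\in\dot H^{-1/2}$, then for $t\ge t_0$*
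$$\|w(t)\|_{(-1/2)}\le\|w(t_0)\|_{(-1/2)}\exp\Big(C_*\big(\|u_1(t_0)\|_2^2+\|u_2(t_0)\|_2^2\big)\Big).$$

*Proof.* By (3.1), $w$ is continuous with values in $\dot H^{-1/2}$. Put $U=(u_1+u_2)/2$ and $\Lambda=(-\Delta)^{1/2}$. For $t>t_0$,
$$\frac12\frac d{dt}\|w\|_{(-1/2)}^2+\|w\|_{(1/2)}^2=-\langle U\cdot\nabla w,\Lambda^{-1}w\rangle-\langle w\cdot\nabla U,\Lambda^{-1}w\rangle .$$
Since $\nabla\cdot U=0$, the first pairing equals $\frac12\langle[\Lambda^{-1},U\cdot\nabla]w,w\rangle$. For the same reason, $\hat U(\xi-\eta)\cdot\eta=\hat U(\xi-\eta)\cdot\xi$. Hence
$$|\hat U(\xi-\eta)\cdot\eta|\,\Big|\frac1{|\xi|}-\frac1{|\eta|}\Big|\le|\hat U(\xi-\eta)|\,\min(|\xi|,|\eta|)\,\frac{|\xi-\eta|}{|\xi||\eta|}\le\frac{|\xi-\eta|\,|\hat U(\xi-\eta)|}{|\xi|}.$$
Both pairings are therefore bounded by a constant times
$$\iint|\xi-\eta|\,|\hat U(\xi-\eta)|\,|\hat w(\eta)|\,\frac{|\hat w(\xi)|}{|\xi|}\,d\xi\,d\eta\ \lesssim\ \|\nabla U\|_2\,\|w\|_{(1/2)}\,\|w\|_{(-1/2)} .$$
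For the last inequality we applied Hölder's inequality and $\dot H^{1/2}\subset L^4$ to the functions with Fourier transforms $|\hat w|$ and $|\xi|^{-1}|\hat w|$.

It follows that
$$\frac d{dt}\|w\|_{(-1/2)}^2\lesssim\|\nabla U\|_2^2\,\|w\|_{(-1/2)}^2 .$$
Grönwall's lemma and the energy equality finish the proof. ∎

The next lemma is the reason why no smallness of the solution is needed.

**Lemma 3.2.** *If $u\in X_{\log}$ solves (1.1), then*
$$\limsup_{t\to0}\frac{\|u(t)\|_2^2}{\log(1/t)}\le\mathcal E(a).$$

*Proof.* Regard $E=\|u(t)\|_2^2$ as a function of $L=\log(1/t)$. By assumption $E=O(L)$ as $L\to\infty$. Hence
$$\big|\widehat{B(u,u)}(t,\xi)\big|\lesssim|\xi|\int_0^t\|u(s)\|_2^2\,ds\lesssim|\xi|\,tL .$$
Let $R^2=t^{-1}L^{-3/4}$, and let $u_R$ be the part of $u(t)$ with frequencies $|\xi|<R$. Then
$$\|u_R\|_2\le\|e^{t\Delta}a\|_2+O(R^2tL)=\|e^{t\Delta}a\|_2+O(L^{1/4}).$$

Fix $\mathcal E(a)<\kappa<\kappa'$. For large $L$ we have $\|u_R\|_2^2\le\kappa L$. The energy equality then gives
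$$\frac{dE}{dL}=2t\|\nabla u\|_2^2\ge2tR^2\big(E-\|u_R\|_2^2\big)\ge2L^{-3/4}(E-\kappa L).$$
So, for all large $L$, the function $\Phi=E-\kappa'L$ satisfies
$$\frac{d\Phi}{dL}\ge2L^{-3/4}\Phi+2(\kappa'-\kappa)L^{1/4}-\kappa'\ge2L^{-3/4}\Phi .$$
If $\Phi$ were positive at one such $L$, it would grow at least like $\exp(8L^{1/4})$. This contradicts $E=O(L)$. Thus $E\le\kappa'L$ for large $L$. ∎

**Proof of Theorem 1.2 (i).** Write $K(u)=\sup_t\sqrt t\|u(t)\|_\infty$. We first show that
$$[B(u,v)]_\alpha\le C_n\alpha^{-1}K(u)\,[v]_\alpha.\tag{3.2}$$
Fix a ball $Q$ with center $x$ and radius $r$. Tile $\mathbb R^n$ by the cubes $Q_j=x+rj+[0,r)^n$, $j\in\mathbb Z^n$. For $0<s<t<r^2$, (F1) and Young's inequality give
$$\|e^{(t-s)\Delta}\mathbb P\nabla\cdot(1_{Q_j}F)\|_{L^2(Q)}\lesssim(t-s)^{-1/2}(1+|j|)^{-n-1}\|F\|_{L^2(Q_j)} .$$
Substituting $s=\rho t$, we get
$$\|B(u,v)(t)\|_{L^2(Q)}\lesssim K(u)\sum_j(1+|j|)^{-n-1}\int_0^1\frac{\|v(\rho t)\|_{L^2(Q_j)}}{\sqrt{\rho(1-\rho)}}\,d\rho .$$
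The norm of $t\mapsto\|v(\rho t)\|_{L^2(Q_j)}$ in $L^2((0,r^2),t^{-\alpha}dt)$ is at most $C\rho^{(\alpha-1)/2}r^{n/2-\alpha}[v]_\alpha$. Minkowski's inequality and the bound $\int_0^1\rho^{\alpha/2-1}(1-\rho)^{-1/2}d\rho\lesssim\alpha^{-1}$ now yield (3.2).

By [KoT], if $\|a\|_{BMO^{-1}}$ is small, the iterates $u_0=0$, $u_{k+1}=e^{t\Delta}a-B(u_k,u_k)$ converge in $X_0$ to the solution $u$, and $\|u_k\|_{X_0}\lesssim\|a\|_{BMO^{-1}}$. For small $c_n$, (3.2) gives
$$[u_{k+1}]_\alpha\le\|a\|_{Q_\alpha^{-1}}+\tfrac12[u_k]_\alpha .$$
By Fatou's lemma, $[u]_\alpha\le2\|a\|_{Q_\alpha^{-1}}$. Finally, $K(u)\lesssim\|a\|_{BMO^{-1}}\le\|a\|_{Q_\alpha^{-1}}$. ∎

**Proof of Theorem 1.2 (ii).** Take $\varepsilon_0=1/(32C_*)$, and assume that $\mathcal E(a)<\varepsilon_0$.

*Step 1. Uniqueness.* Let $u_1,u_2\in X_{\log}$ solve (1.1). By (3.1), for small $t_0$,
$$\|u_1(t_0)-u_2(t_0)\|_{(-1/2)}\lesssim t_0^{1/4}\log(1/t_0).$$
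By Lemma 3.2, $\|u_i(t_0)\|_2^2\le\varepsilon_0\log(1/t_0)$ for small $t_0$. Lemma 3.1 then gives, for $t\ge t_0$,
$$\|u_1(t)-u_2(t)\|_{(-1/2)}\lesssim t_0^{1/4-1/16}\log(1/t_0).$$
Letting $t_0\to0$, we obtain $u_1=u_2$.

*Step 2. Existence.* Let $s_j=2^{-j}$, and let $u_j$ be the Leray solution with datum $a^j=e^{s_j\Delta}a$. For large $j$,
$$\|a^j\|_2^2\le\varepsilon_0\log(1/s_j),\qquad \|a^{j+1}-a^j\|_{(-1/2)}\lesssim s_j^{1/4}\|a^{j+1}\|_2 .$$
Lemma 3.1 gives
$$\|u_{j+1}(t)-u_j(t)\|_{(-1/2)}\lesssim\sqrt j\,s_j^{3/16}.$$
By (F2), $2t\|\nabla u_j(t)\|_2^2\le\|a^j\|_2^2\lesssim j$. We now use the interpolation inequality $\|f\|_2\le\|f\|_{(-1/2)}^{2/3}\|f\|_{(1)}^{1/3}$ and sum over $j$. It follows that $u_j(t)$ converges in $L^2$ to some $u(t)$, with
$$\|u(t)-u_j(t)\|_2\lesssim\sqrt j\;s_j^{1/8}\,t^{-1/6}\qquad(t>0).\tag{3.3}$$

By continuous dependence, $u$ is a Leray solution on each interval $[t_0,\infty)$ with $t_0>0$. Estimates (3.1) and (3.3) allow us to pass to the limit in (1.1). For small $t$, choose $j$ with $s_j\le t^2<2s_j$. Then
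$$\|u(t)\|_2\le\|a^j\|_2+C\sqrt j\,t^{1/12}\lesssim\sqrt{\log(1/t)} .$$
Hence $u\in X_{\log}$.

*Step 3. The data of Theorem 1.1.* Split $1_{\{|x|<1\}}a_N$ at $|x|=\sqrt t$. The inner part has $L^1$ norm $O(\sqrt t)$, so its heat evolution at time $t$ has $L^2$ norm $O(1)$. The outer part has squared $L^2$ norm $O(\log(1/t))$. Thus $\mathcal E(a)<\infty$, and Theorem 1.1 (i) shows that $u^\vartheta\in X_{\log}$. ∎

**Proof of Theorem 1.2 (iii).** Choose $R>1$ so that $a$ is supported in $\{|x|<R-1\}$. Then $\|e^{t\Delta}a\|_{L^2(|x|>R)}^2\le C_a$ for $t\le1$. Since $\|e^{t\Delta}a\|_2$ is nonincreasing, for $t_0<1$ we have
$$\big(\|e^{t_0\Delta}a\|_2^2-C_a\big)\frac{t_0^{1-\alpha}}{1-\alpha}\le\int_0^{t_0}\!\!\int_{|y|<R}|e^{t\Delta}a|^2t^{-\alpha}\,dy\,dt\le R^{2-2\alpha}\|a\|_{Q_\alpha^{-1}}^2 .$$
Choose $1-\alpha=1/\log(1/t_0)$, so that $t_0^{1-\alpha}=1/e$. Then
$$\frac{\|e^{t_0\Delta}a\|_2^2-C_a}{\log(1/t_0)}\le e\,R^{2-2\alpha}(1-\alpha)^2\|a\|_{Q_\alpha^{-1}}^2 .$$
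Letting $t_0\to0$ completes the proof. ∎
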